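\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ical}{\mathcal I}
\title{Collective Tree Exploration on Random Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast $k$ robots can explore an unknown tree that is drawn at random. For a uniformly random binary tree with $n$ vertices and every team size $k\le n$, we show that the optimal expected number of rounds is
\[
\Theta\left(\frac nk+\sqrt n\left(\frac{\log n}{\log(2+k\log^{3/2}n/\sqrt n)}\right)^{3/2}\right).
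\]
The lower bound holds for randomized algorithms that know the distribution. The upper bound follows from a deterministic guarantee valid on all trees, so random trees are worst-case instances. In particular, the randomized competitive ratio of collective tree exploration is $\Theta((\log k/\log\log k)^{3/2})$, and randomization helps by at most a constant factor. More generally, for $2\le\Lambda\le\sqrt k$, the best guarantee of the form $O(\Lambda n/k+gD)$ on trees of depth $D$ has $g=\Theta((\log k/\log\Lambda)^{3/2})$.
\end{abstract}

\section{Introduction}
A team searching an unknown environment faces a basic difficulty: it learns where the work is only by doing it, and sending help takes time. The \emph{collective tree exploration} problem \cite{FGKP06} isolates this difficulty. A team of $k$ robots starts at the root of an unknown tree and must visit all of its vertices. Each robot crosses at most one edge per round, and everything that one robot sees is known to the others. With a map, a tree with $n$ vertices and depth $D$ takes $\OPT=\Theta(n/k+D)$ rounds. The central question of the area is how much more time is needed without one.

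The best published upper bound on the competitive ratio is $O(\log^2k)$ \cite{CM26}, and the best published lower bound is $\Omega(\log k/\log\log k)$ \cite{DLS07,DMN20}. The hard trees of \cite{DLS07,DMN20} are built by an adversary who watches a deterministic algorithm and places work where robots are scarce. This leaves room for three hopes. Randomization might help, typical trees might be easy, and side information might remove the difficulty. Cosson, Huang, Mitzenmacher, and Vakilian \cite{CHMV26} pursue the third, using predictions of subtree sizes. We settle the first two.

\paragraph{Random trees.} We consider the simplest input distribution: the uniform distribution on rooted ordered trees with $n$ vertices in which every vertex has zero or two children ($n\ge3$ odd). We call such a tree a \emph{random binary tree}. Its expected depth is $\Theta(\sqrt n)$, so the offline benchmark is $\Theta(n/k+\sqrt n)$.

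\subsection{Our Results and Techniques}
Our first result determines the average-case exploration time.

\begin{theorem}[Random Trees]\label{thm:random}
Let $1\le k\le n$ and $x=k\log^{3/2}n/\sqrt n$. The minimum, over all randomized algorithms, of the expected time for $k$ robots to explore a random binary tree with $n$ vertices is
\[
\Theta\left(\frac nk+\sqrt n\left(\frac{\log n}{\log(2+x)}\right)^{3/2}\right).
\]
A deterministic algorithm attains this bound.
\end{theorem}

Table~\ref{tab:regimes} lists three regimes. The team achieves a linear speedup if and only if $k=O(\sqrt n/\log^{3/2}n)$.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
\textbf{Team size}&\textbf{With a map}&\textbf{Without a map}\\
\midrule
$k\le\sqrt n/\log^{3/2}n$&$n/k$&$n/k$\\
$k=\sqrt n$&$\sqrt n$&$\sqrt n\,(\log n/\log\log n)^{3/2}$\\
$k=n^{1/2+\varepsilon}$, fixed $\varepsilon\le1/2$&$\sqrt n$&$\varepsilon^{-3/2}\sqrt n$\\
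\bottomrule
\end{tabular}
\caption{Optimal expected time on a random binary tree for large $n$, up to absolute constants.}
\label{tab:regimes}
\end{table}

Our second result shows that no family of trees is harder.

\begin{theorem}[Worst-Case Tradeoff]\label{thm:tradeoff}
For every $2\le\Lambda\le k$, there is a deterministic algorithm that explores every tree in
\[
O\left(\Lambda\frac nk+\left(\frac{\log k}{\log\Lambda}\right)^{3/2}D\right)
\]
rounds. Conversely, if $2\le\Lambda\le\sqrt k$ and a randomized algorithm explores every tree in at most $\Lambda n/k+gD$ expected rounds, then $g=\Omega((\log k/\log\Lambda)^{3/2})$.
\end{theorem}

\begin{corollary}[Competitive Ratio]\label{cor:ratio}
The competitive ratio of randomized collective tree exploration against an oblivious adversary is $\Theta((\log k/\log\log k)^{3/2})$, and a deterministic algorithm attains it.
\end{corollary}

Cosson and Massouli\'e \cite{CM25} conjectured that randomness is not a key resource in collective exploration. Corollary~\ref{cor:ratio} confirms this for synchronous robots with full communication. The two ends of the tradeoff are also informative. Constant $\Lambda$ gives $O(n/k+D\log^{3/2}k)$ rounds, with an optimal second term. Taking $\Lambda=\max\{2,k^{\varepsilon/(1+\varepsilon)}\}$ shows that $k\ge(n/D)^{1+\varepsilon}$ robots finish in $O(\varepsilon^{-3/2}D)$ rounds, for $0<\varepsilon\le1$. Time $O(D)$ was previously known for $k\ge Dn^{1+\varepsilon}$ \cite{DDK15}.

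The lower bound is our main contribution. The revealed but unvisited vertices of a random tree behave like a critical branching population, whose density fluctuates at logarithmically many scales. We turn these fluctuations into \emph{prices}. The price of a region rises when its population has just grown, so a typical new vertex is expensive. On the other hand, prices are martingales at each location and vary slowly along edges, so a robot of unit speed sees only a constant average price. Hence robots rarely reach new vertices.

The algorithm has three ingredients. It responds to an overloaded region by slowing down its surroundings gradually. It lets understaffed regions \emph{advance on credit}, so that they do not stall the rest of the tree. Finally, it pipelines the movement of robots across scales.

Since random trees need no adversary, they also limit what predictions can achieve. In the model of \cite{CHMV26}, each revealed vertex $u$ comes with an estimate $\hat n_u$ of its subtree size $n_u$. The errors are the distortion $\mu=(\max_u\hat n_u/n_u)(\max_un_u/\hat n_u)$, the maximum error $E=\max_u|\hat n_u-n_u|$, and the total error $E_1=\sum_u|\hat n_u-n_u|$.

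\begin{corollary}[Predictions]\label{cor:pred}
If a randomized algorithm is $f(\mu)$-competitive for all $k$, with $f$ nondecreasing, then $f(\mu)=\Omega((\log\mu/\log\log\mu)^{3/2})$. No randomized algorithm guarantees $O(\OPT+E_1/n)$ or $O(\OPT)+o(E)$ expected rounds for all $k$.
\end{corollary}

\subsection{Related Work}
Fraigniaud, G\k{a}sieniec, Kowalski, and Pelc \cite{FGKP06} gave an $O(k/\log k)$-competitive algorithm. The ratio was later reduced in \cite{Cos24,CM24}, and then to $O(\log^2k)$ in \cite{CM26}. These three papers work in an asynchronous model, where $\Omega(\log^2k)$ is necessary for deterministic algorithms \cite{CM25}. Our bound shows that synchronous robots do strictly better. For randomized algorithms, Ortolf and Schindelhauer \cite{OS12} proved a lower bound of $\Omega(\sqrt{\log k}/\log\log k)$ on grids with rectangular obstacles. Avis and Devroye \cite{AD17} study parallel search of random trees in a model without travel times.

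Several of our tools have earlier sources. Our target distribution is the minimizer of the power regularizer of \cite{CM26}, and lengthening a finished leaf is a device from the analyses in \cite{BCR22,CM26}. Robots that combine depth-first search with a moving target appear in \cite{Cos24}. Rounding in favor of the heaviest child is taken from \cite{DDK15,CHMV26}. The prices are in the spirit of the multiscale test functions of Ajtai, Koml\'os, and Tusn\'ady \cite{AKT84}, and identity \eqref{eq:many} is a form of size-biasing \cite{LPP95}.

\section{Preliminaries}
Let $T$ be a rooted tree with root $r$, $n\ge2$ vertices, and depth $D$. We write $p(u)$ for the parent of $u$ and $T_u$ for its subtree, and we say that $v$ is \emph{below} $u$ if $v\in T_u$. The children of a vertex are revealed when it is first visited. Communication and computation are free. We write $\log$ for the binary logarithm, and all implicit constants are absolute.

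In a \emph{Galton--Watson tree}, each vertex independently receives a uniform \emph{sign}. It has two children if the sign is $+1$, and none if the sign is $-1$. Conditioned on having $n$ vertices, this is a random binary tree. We use two classical facts.

First, $z$ independent Galton--Watson trees have $m$ vertices in total with probability $\frac zm\Pr[\Sigma_m=-z]$, where $\Sigma_m$ is a sum of $m$ uniform signs \cite{Dwa69}. By unimodality $\Pr[\Sigma_m=-z]\le1/(z+1)$, so this probability is at most $1/m$. The formula also gives $\Pr[|T|=n]=\Theta(n^{-3/2})$ for odd $n$, and $\Pr[|T|>m]=O(m^{-1/2})$. Second, a random binary tree has expected depth $\Theta(\sqrt n)$ \cite{FO82}.

\section{The Lower Bound}\label{sec:lower}
In this section, we prove the lower bound in Theorem~\ref{thm:random}. Section~\ref{sec:forest} states the main estimate, which concerns unconditioned forests. Sections~\ref{sec:prices}--\ref{sec:induction} prove it, and Section~\ref{sec:transfer} transfers it to trees of a given size.

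\subsection{Forests and helpers}\label{sec:forest}
Consider a tree with a set $B$ of $w$ vertices, none below another. The subtrees rooted in $B$ are independent Galton--Watson trees, which we call the \emph{forest}. The rest of the tree is fixed. The robots start outside the forest and follow a deterministic algorithm.

For the analysis, we let a \emph{helper} reveal additional vertices. The initial \emph{frontier} is $F_0=B$. In round $t=0,1,\dots$, a set $A_t\subseteq F_t$ is \emph{opened}. It consists of the vertices of $F_t$ that robots enter in this round, and of those that the helper selects based on the earlier openings and their signs. Replacing each opened vertex by its children gives $F_{t+1}$. The robots ignore the helper. Every forest vertex they visit is opened, so it suffices to bound the number of openings.

Let $\Fcal_t$ be the history before round $t$. It determines $A_t$ and the moves in round $t$. We reveal the signs of $A_t$ one at a time in a fixed order, so each is a fresh coin flip. For a frontier vertex $z$, the number $w_z$ of frontier vertices below $z$ then changes by the revealed sign whenever a vertex below $z$ is opened. Hence
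\begin{equation}\label{eq:mart}
w_z\quad\text{and}\quad w_z^2-\#\{\text{vertices opened below }z\}\quad\text{are martingales.}
\end{equation}
In particular, $\E|F_t|=w$. Fix a horizon $H$, and let $f(v)\ge0$ be determined just before the sign of $v$ is revealed. At that moment $v$ has, in expectation, one descendant in $F_H$. Therefore
\begin{equation}\label{eq:many}
\E\sum_{v\text{ opened}}f(v)=\E\sum_{u\in F_H}\ \sum_{\substack{v\text{ opened}\\u\text{ below }v}}f(v).
\end{equation}

\begin{proposition}[Speed limit]\label{prop:forest}
There are constants $C_0,c_0>0$ such that the following holds for all integers $\ell\ge0$ and $h\ge C_04^\ell$. There is a helper that opens the whole frontier in each round divisible by $8^\ell$ and such that, for every instance and algorithm, the number $N$ of vertices opened in the first $2^h$ rounds satisfies
\[
\E N\le80\cdot2^h\left(8^{-\ell}w+e^{-c_0h/4^\ell}k\right).
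\]
\end{proposition}

For $\ell=0$, the helper opens everything and $\E N=2^hw$. We proceed by induction on $\ell$, with $c_0=2^{-20}$ and $C_0$ sufficiently large.

\paragraph{Overview.} The exponent $3/2$ has a simple source. Suppose that the frontier advances at speed $\delta^3$. A cluster of $W$ frontier vertices lies at distance about $W$ from its neighbors, and its size changes by a factor $1\pm\delta$ every $W/\delta$ rounds. To follow these changes, a $\delta$ fraction of the robots must travel for $W$ rounds, which wastes a $\delta^2$ fraction of the team's time. Ignoring them leaves a mismatch of variance $\delta^2$. Either way, each of the $h$ scales costs a factor $1-\Theta(\delta^2)$ in efficiency.

\subsection{Prices}\label{sec:prices}
Fix $\ell\ge1$ and $h\ge C_04^\ell$, and put
\[
H=2^h,\qquad L=8^\ell,\qquad\delta=2^{-\ell},\qquad\gamma=2^{-12}\delta^2,\qquad h'=\lceil h/2\rceil.
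\]
A \emph{tick} is a round divisible by $L$. Until Section~\ref{sec:induction}, we assume only that the whole frontier is opened at every tick.

A \emph{window} of level $i$ is an interval $I=[a,a+2^{i+1})\subseteq[0,H)$ with $a$ divisible by $2^{i+1}$. Its first and second halves are $I^-$ and $I^+$. The binary expansion of $t$ shows that
\begin{equation}\label{eq:binary}
\text{the intervals $I^-$ with $t\in I^+$ are disjoint, and those of higher level come earlier.}
\end{equation}
A window $I$ of level $j$ is \emph{admissible} if $h'\le j<h-2\ell$ and $I$ lies in the second half of a window of level $j+2\ell$. We denote the first half of that larger window by $J(I)$, and we write $\tau_I=2^j$. The interval $J(I)$ starts with a tick and contains $\delta\tau_I$ ticks. Let $\Ical(t)$ be the set of admissible windows $I$ with $t\in I^+$.

The \emph{cells} of an admissible window $I$ are the vertices in the frontier at the start of $J(I)$. For a cell $z$, let $W=W_{I,z}$ be the number of frontier vertices below $z$ at the start of $I$, and let $\theta=\lceil\delta W\rceil$. Add up the signs revealed below $z$ during $I^-$, stopping early if the sum reaches $\pm\theta$. Call the result $M$, and set
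\[
\phi_{I,z}=\frac{\delta M}{8\theta}\in[-\delta/8,\delta/8].
\]
The cell is \emph{active} if at least $\theta^2/32$ vertices below it are opened during $I^-$. If $W=0$, we set $\phi_{I,z}=0$ and call the cell inactive.

We extend these numbers to the tree by a ramp. Let $\rho_I(v)$ be the number of ancestors of $v$, including $v$, that are opened at ticks in $J(I)$. Define
\[
\phi_I(v)=\frac{\rho_I(v)}{\delta\tau_I}\,\phi_{I,z}\quad\text{if $v$ is below the cell $z$,}
\]
and $\phi_I(v)=0$ if $v$ is below no cell. We always have $\rho_I(v)\le\delta\tau_I$, with equality if $v$ is in the frontier after $J(I)$ ends. The \emph{price} of $v$ in round $t$ is
\[
\lambda_t(v)=\prod_{I\in\Ical(t)}(1+\phi_I(v))>0.
\]
For $v\in F_t$, let $b_t(v)$ be the number of windows in $\Ical(t)$ whose cell above $v$ is active. Both quantities are determined by $\Fcal_t$. Also, $\lambda_t(v)=\lambda_t(p(v))$ for $v\in F_t$.

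The first lemma says that frontier vertices with many active cells are usually expensive.

\begin{lemma}[Frontier prices]\label{lem:frontier}
For every $t<H$, we have $\E\sum_{v\in F_t}(1+\gamma)^{b_t(v)}/\lambda_t(v)\le w$.
\end{lemma}
\begin{proof}
Fix an admissible $I$, condition on the history at its start, and fix a cell $z$ with $W\ge1$. Write $\phi=\phi_{I,z}$, and let $W'$ be the number of frontier vertices below $z$ at the end of $I^-$. We first show that
\begin{equation}\label{eq:cell}
\E\left[W'\,\frac{1+\gamma\mathbf1_{z\text{ active}}}{1+\phi}\right]\le W.
\end{equation}
Let $m$ be the number of signs summed in $M$. Then $\E M=0$ and $\E M^2=\E m=:V$. Let $Y$ indicate that $|M|=\theta$ or $m\ge\theta^2/32$. An active cell has $Y=1$. Moreover $Y\le(M^2+32m)/\theta^2$, so $\E Y\le33V/\theta^2$.

Replace the indicator in \eqref{eq:cell} by $Y$. Both $M$ and $Y$ are known when the summation stops, so by \eqref{eq:mart} we may then replace $W'$ by $W+M$. This number lies in $[0,2W]$, because $\theta\le W$. Since $(1+\gamma Y)/(1+\phi)\le1-\phi+2\phi^2+2\gamma Y$, the left side of \eqref{eq:cell} is at most
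\[
W-\frac{\delta V}{8\theta}+4W\left(\frac{\delta^2}{64}+33\gamma\right)\frac V{\theta^2}
\le W-\frac{\delta V}{8\theta}+\frac{\delta^2WV}{8\theta^2}\le W,
\]
where the last step uses $\delta W\le\theta$.

Now list $\Ical(t)$ as $I_1,I_2,\dots$ by decreasing level. By \eqref{eq:binary}, the intervals $I_i^-$ are disjoint and in chronological order, and so are the intervals $J(I_i)$. Give each frontier vertex initial weight $1$, and let children inherit weights. At the end of $I_i^-$, multiply the weights below each cell $z$ of $I_i$ by $(1+\gamma\mathbf1_{z\text{ active}})/(1+\phi_{I_i,z})$.

Each cell of $I_i$ lies below one cell of each earlier window in the list. Hence, at the start of $I_i^-$, the weights are constant below each cell of $I_i$. By \eqref{eq:cell}, the expected total weight does not increase over $I_i^-$. At all other times it is a martingale. The total weight at time $t$ is the sum in the statement.
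\end{proof}

The second lemma says that a robot cannot profit from the prices.

\begin{lemma}[Robot prices]\label{lem:robot}
If $X_t$ is the position of a robot at the start of round $t$, then $\E\sum_{t<H}\lambda_t(X_t)\le2H$.
\end{lemma}
\begin{proof}
Let $I$ be admissible and start at time $a$. Let $\lambda_I$ be the product of the factors $1+\phi_{I'}$ over the windows $I'\in\Ical(t)$ of higher level than $I$. This product is the same for all $t\in I$ and is determined by $\Fcal_a$. Put $\psi_I=\lambda_I\phi_I$. Telescoping gives
\begin{equation}\label{eq:tele}
\lambda_t=1+\sum_{I\in\Ical(t)}\psi_I.
\end{equation}
Since $\E[\phi_{I,z}\mid\Fcal_a]=0$ for every cell $z$, we have $\E\psi_I(X_a)=0$.

We next bound the change of $\psi_I$ along an edge. For each $I'$ above, $J(I')$ ends before $J(I)$ starts. Hence $\lambda_I$ is constant on $T_z\cup\{p(z)\}$ for every cell $z$ of $I$. Call $(p(u),u)$ an \emph{$I$-edge} if $u$ is opened at a tick in $J(I)$. Then $\psi_I$ changes only across $I$-edges, and by at most $\lambda_I(u)/(8\tau_I)$.

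Let $x$ be an endpoint of such an edge, and let $t\in I$. If $I''\in\Ical(t)$ has lower level than $I$, then $J(I'')$ starts after $J(I)$ ends, so $\phi_{I''}(x)=0$. Thus $\lambda_t(x)\ge\frac78\lambda_I(u)$. It follows that, for all $t'\in I^+$,
\[
\psi_I(X_{t'})\le\psi_I(X_a)+\frac1{7\tau_I}\sum_{t\in I}\lambda_t(X_t)\,\mathbf1[\text{the robot crosses an $I$-edge in round $t$}].
\]
Sum this over the $\tau_I$ rounds $t'\in I^+$ and over all admissible $I$. For a fixed $t$, the intervals $J(I)$ with $t\in I$ are disjoint by \eqref{eq:binary}, so round $t$ is counted at most once on the right. With \eqref{eq:tele}, this yields $\E\sum_t\lambda_t(X_t)\le H+\frac17\E\sum_t\lambda_t(X_t)$. All terms are bounded, and the lemma follows.
\end{proof}

\subsection{Many cells are active}
The robots might try to avoid active cells by working in bursts. An entropy argument shows that they cannot do so at most levels.

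\begin{lemma}[Active cells]\label{lem:active}
We have $\E\sum_{t<H}\sum_{v\in A_t}b_t(v)\ge\frac h{20}\E N$.
\end{lemma}
\begin{proof}
Fix $u\in F_H$, and let $S$ be the set of rounds in which an ancestor of $u$ is opened. It contains all ticks, so $|S|\ge H/L$. Write $s(I)=|S\cap I|$, and let $\Delta_i$ be the sum of $|s(I^+)-s(I^-)|$ over the windows of level $i$.

A uniform element of $S$ has entropy at least $h\ln2-\ln L$. Expose its binary digits from the most significant one. The chain rule and Pinsker's inequality give
\[
\sum_{I:\,s(I)>0}\frac{s(I)}{|S|}\left(\frac{s(I^+)-s(I^-)}{s(I)}\right)^2\le2\ln L.
\]
The weights $s(I)/|S|$ sum to $h$, so Cauchy--Schwarz gives $\sum_i\Delta_i\le|S|\sqrt{2h\ln L}$.

Fix a level $j$ with $h'\le j<h-2\ell$. Its admissible windows contain at least $(|S|-\Delta_{j+2\ell})/2$ elements of $S$. Their first halves therefore contain at least $|S|/4-\Delta_{j+2\ell}/4-\Delta_j/2$ elements.

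Call a vertex \emph{early} for level $j$ if, for some admissible $I$ of level $j$ and some cell $z$, it is the $i$-th vertex opened below $z$ during $I^-$, with $i<\theta^2/32$. Below an inactive cell, all vertices opened during $I^-$ are early. Let $e_j(u)$ be the number of early ancestors of $u$. Discarding the windows whose cell above $u$ is inactive removes at most $e_j(u)$ elements from the first halves. Passing to the second halves of the remaining windows loses at most $\Delta_j$ more.

Let $K=\lfloor h/2\rfloor-2\ell$ be the number of levels $j$. Summing over $j$, the values $b_t(v)$ at the opened ancestors $v$ of $u$ add up to at least
\begin{equation}\label{eq:path}
\left(K/4-2\sqrt{2h\ln L}\right)|S|-\sum_je_j(u).
\end{equation}

It remains to count early vertices. A pair $(I,z)$ has none if $\theta\le1$. Otherwise $\theta\le2\delta W$, and it has at most $\delta^2W^2/8$. By \eqref{eq:mart}, $\E\sum_zW_{I,z}^2$ equals the expected number of cells plus the expected number of openings from the start of $J(I)$ to the start of $I$. All cells are opened in the first round of $J(I)$. Hence $\E\sum_zW_{I,z}^2$ is at most twice the expected number of openings in the window of level $j+2\ell$ that contains $I$. That window contains $1/(2\delta^2)$ admissible windows of level $j$. So the expected number of early vertices for level $j$ is at most $\E N/8$.

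Sum \eqref{eq:path} over $u\in F_H$ and apply \eqref{eq:many} to each term. This bounds the left side of the lemma from below by $(K/8-2\sqrt{2h\ln L})\,\E N$. Since $\ln L\le4^\ell\le h/C_0$ and $K\ge h/2-h/C_0$, the coefficient is at least $h/20$ for large $C_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:forest}}\label{sec:induction}
Some frontier vertices are cheap although they have many active cells. We hand these to a faster helper, which the induction supplies.

Split $[0,H)$ into \emph{blocks} of $2^{h'}$ rounds. At the start $t$ of a block, let
\[
B_t=\{v\in F_t:(1+\gamma)^{b_t(v)}>640\,\lambda_t(v)\}.
\]
During the block, the helper follows the rule for $(\ell-1,h')$ in the subtrees rooted in $B_t$. Elsewhere it opens the frontier at ticks and does nothing else. The rule for $(\ell-1,h')$ exists because $h'\ge C_04^{\ell-1}$. It opens its whole frontier at every tick, so the three lemmas apply. In particular, $\E|B_t|\le w/640$ by Lemma~\ref{lem:frontier}.

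Call a vertex $v\in A_t$ \emph{typical} if $b_t(v)\ge h/40$. Since $b_t\le h$, Lemma~\ref{lem:active} shows that the expected number of typical vertices is at least $\E N/40$. Put $s=h/4^\ell$. Each typical vertex is of one of three kinds.

\begin{enumerate}
\item It is opened below $B_t$ during the block starting at $t$. Condition on $\Fcal_t$ and on all signs outside these subtrees. No robot has entered them, so they form an instance as in Section~\ref{sec:forest}. Since $h'/4^{\ell-1}\ge2s$, the induction hypothesis bounds the expected number of such vertices, over all blocks, by
\[
80H\left(\frac8L\cdot\frac w{640}+e^{-2c_0s}k\right)=\frac{Hw}L+80Hke^{-2c_0s}.
\]
\item It is opened at a tick. The expected number of such vertices is at most $Hw/L$.
\item It is neither of these, so a robot enters it from its parent in some round $t$. The set $\Ical(t)$ is constant on each block, and within a block frontier vertices inherit $\lambda_t$ and $b_t$ from their ancestors. Hence
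\[
\lambda_t(p(v))=\lambda_t(v)\ge(1+\gamma)^{h/40}/640\ge e^{2c_0s}/640.
\]
By Lemma~\ref{lem:robot}, the expected number of such vertices is at most $1280Hke^{-2c_0s}$.
\end{enumerate}
Altogether, $\E N\le80H(w/L+680ke^{-2c_0s})$. Since $s\ge C_0$, we have $680\le e^{c_0s}$, which completes the induction.\qed

\subsection{Conditioning on the size}\label{sec:transfer}
\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:random}]
The bound $(n-1)/k$ is trivial, and we may assume that $n$ is large. By fixing the random bits, we may also assume that the algorithm is deterministic. Extend it arbitrarily to trees of other sizes, and run it on a Galton--Watson tree $T$.

Let $m=\lceil n/5\rceil$. Expose the first $m$ vertices in breadth-first order, and let $B$ be the resulting frontier, which is empty if $|T|\le m$. Then $\E|B|=1$ and $\Pr[B\ne\varnothing]=O(n^{-1/2})$. Let $\mathcal E$ be the event that the robots visit at least $m$ vertices below $B$ within $H=2^h$ rounds. It occurs whenever they explore a tree of size $n$ in that time. Proposition~\ref{prop:forest} and Markov's inequality give
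\[
\Pr[\mathcal E]=O\left(\frac Hn\left(8^{-\ell}+\frac k{\sqrt n}e^{-c_0h/4^\ell}\right)\right).
\]
Once the sign of the $m$-th such vertex is revealed, the unexposed part of $T$ consists of independent Galton--Watson trees. They have exactly $n-2m$ vertices with probability $O(1/n)$. Dividing by $\Pr[|T|=n]=\Theta(n^{-3/2})$, we obtain
\begin{equation}\label{eq:cond}
\Pr[\mathcal E\mid|T|=n]=O\left(\frac H{\sqrt n}\left(8^{-\ell}+\frac k{\sqrt n}e^{-c_0h/4^\ell}\right)\right).
\end{equation}

Let $s=\log(2+x)\ge1$ and $\beta=(\log n/s)^{3/2}$. Note that $\beta=\Omega(1)$ because $k\le n$. For a small constant $\varepsilon$, let $H$ be the largest power of two not exceeding $\varepsilon\beta\sqrt n$. Then $h\ge\frac13\log n$. Let $\ell\ge0$ be the largest integer with $4^\ell\le h/(Cs)$, where $C=\max\{C_0,1/c_0\}$. Then $8^{-\ell}=O(1/\beta)$, and
\[
\frac k{\sqrt n}e^{-c_0h/4^\ell}\le\frac k{x\sqrt n}=\log^{-3/2}n\le\frac1\beta.
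\]
So \eqref{eq:cond} is $O(\varepsilon)$. If no such $\ell$ exists, then $\beta=O(1)$. In that case we use the base case $\E N=Hw$, which replaces the right side of \eqref{eq:cond} by $O(H/\sqrt n)=O(\varepsilon)$. For small $\varepsilon$, the exploration therefore lasts more than $H=\Omega(\beta\sqrt n)$ rounds with probability at least $1/2$.
\end{proof}

\section{The Algorithm}\label{sec:upper}
In this section, the tree is arbitrary and the notation of Section~\ref{sec:lower} is no longer in use. We prove the following bound.

\begin{proposition}\label{prop:alg}
Let $s\ge2$ and $k\ge4e^s$. Algorithm~\ref{alg:credit} explores every tree in $O(e^{3s}n/k+(\log k/s)^{3/2}D)$ rounds.
\end{proposition}

Throughout, $q=2\log k\ge s$ and $\nu=2^{-14}(s/q)^{3/2}$.

\paragraph{Overview.} We maintain a weighted virtual tree and a probability distribution on its leaves, which the robots follow. Leaves grow at speed about $\nu$, except for a set of stopped leaves where robots are known to be working. If the stopped leaves have mass above $e^{-2s}$, many robots are busy. Otherwise a potential increases at rate $\Omega(\nu)$. A leaf that needs robots but has too few is allowed to keep growing. The total length granted on credit in this way is small, because every fixed branch is well staffed most of the time.

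\subsection{Posts and jobs}
Time is divided into \emph{steps} of two rounds. Each robot has a \emph{post}, a visited vertex that moves by at most one edge at the start of each step. In every round the robots decide in a fixed order, and a child is \emph{free} if it is unvisited and no earlier robot has chosen it.

A robot without a job moves toward its post. If it is already there and the post has a free child, it starts a \emph{job} by moving to that child. Otherwise it waits. During a job, the robot moves to a free child of its current vertex if there is one, and to the parent if not. The job ends when it returns to the vertex where the job began.

A visited vertex is \emph{blocked} if it has an unvisited child, and \emph{live} if it has an unvisited descendant. A robot is \emph{busy} in a step if it makes a job move in that step, or is not at its post after the first round.

\begin{lemma}[Busy robots]\label{lem:busy}
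There are at most $8n$ pairs of a robot and a step in which it is busy. At the end of a step, every robot posted at a blocked vertex was busy, and the subtree of every live vertex other than $r$ contains a robot that was busy.
\end{lemma}
\begin{proof}
Each job move either discovers a vertex or takes its discoverer back to the parent, so there are at most $2n$ job moves. A step with a job move increases the robot's distance to its post by at most $3$. Any other busy step decreases it by at least $1$, and after a step that is not busy the distance is $0$. This gives the first claim.

A robot that is at a blocked post after the first round makes a job move in the second, unless all children get visited. This gives the second claim. Finally, the subtree of a live vertex contains a blocked vertex $v$. If $v\ne r$, its discoverer is still doing a job below $v$.
\end{proof}

\subsection{The virtual tree}
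The \emph{virtual tree} is a growing subtree of visited vertices. Each leaf $v$ carries a value $R_v\ge1$, and each internal vertex $u$ carries a fixed length $d_u\ge1$. For an internal vertex $u$ with virtual children $c$, define
\[
S_u=\Big(\sum_cR_c^{-q}\Big)^{-1/q},\qquad R_u=d_u+S_u,\qquad\pi_c=(S_u/R_c)^q.
\]
The weights $\pi_c$ sum to $1$ over the children of $u$. The \emph{mass} $y_v$ is the product of the weights on the path from $r$ to $v$. For a set $B$ of leaves, $y(B)$ is its total mass. We will use the identities
\begin{equation}\label{eq:id}
R_cy_c^{1/q}=S_{p(c)}y_{p(c)}^{1/q},\qquad y_v^{-1/q}=\frac{R_v}{S_r}\prod_u\left(1+\frac{d_u}{S_u}\right),
\end{equation}
where $v\ne r$ and $u$ ranges over the ancestors of $v$ other than $v$ and $r$.

Initially the virtual tree is the single leaf $r$, with $R_r=1$. To \emph{expand} a live, unblocked leaf $v$ with $R_v\ge2$, we add its $m$ live children as leaves with value $m^{1/q}$, and set $d_v=R_v-1$. Then $S_v=1$, and no existing value or mass changes. Lemma~\ref{lem:busy} gives $m\le k$, so new leaves have value at most $\sqrt2$. Leaves that cease to be live remain in the virtual tree.

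A leaf $v$ is \emph{heavy} if $ky_v\ge4e^s$, and \emph{light} otherwise. It is \emph{covered} if it holds at least $\frac12e^{-s}ky_v$ posts. The speeds of the leaves come from the next lemma.

\begin{lemma}[Speed profile]\label{lem:profile}
For every set $B$ of leaves there are numbers $\sigma_u\in[0,1]$, continuous in the weights, such that $\sigma_u=\sum_c\pi_c\sigma_c$ at internal vertices, $\sigma=0$ on $B$, and $\sigma_r=1-y(B)^{1/s}$. Moreover, for every leaf $v$,
\[
\sum_c|\sigma_c-\sigma_{p(c)}|\le66+12\sqrt{\ln(1/y_v)/s},
\]
where $c\ne r$ ranges over the path from $r$ to $v$.
\end{lemma}
\begin{proof}
Let $M_u=y(B\cap T_u)/y_u$ and $G_u=M_u^{1/s}$. For a child $c$ of $u$, put $\Delta_c=M_c/M_u-1$, or $\Delta_c=0$ if $M_u=0$. Define
\[
a_c=G_u\Delta_c/s,\qquad g_c=G_u+a_c-G_c,\qquad\bar g_u=\sum_c\pi_cg_c.
\]
Then $\sum_c\pi_ca_c=0$. The convex function $1+\Delta/s-(1+\Delta)^{1/s}$ vanishes to first order at $0$, and its second derivative is at least $1/(8s)$ on $(-1,1]$. Hence $g_c\ge G_u\min\{\Delta_c^2,|\Delta_c|\}/(16s)$, and so
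\[
|a_c|\le4\sqrt{g_c/s}+16g_c.
\]
If $\pi_c>1/2$, we instead use $|a_c|\le2\sum_{c'\ne c}\pi_{c'}|a_{c'}|$ and Cauchy--Schwarz. In both cases,
\begin{equation}\label{eq:lin}
|a_c|\le8\sqrt{(1-\pi_c)(g_c+\bar g_u)/s}+32(g_c+\bar g_u).
\end{equation}

Now set $N_r=G_r$ and, from the root downward,
\[
N_c=\min\{1,\ N_u+a_c-g_c/2+\bar g_u/2+\eta_u\},
\]
where $\eta_u\ge0$ is the least number for which $\sum_c\pi_cN_c=N_u$. It exists because this mean is at most $N_u$ at $\eta_u=0$ and increases continuously to $1$. The mean is strictly increasing until all $N_c$ equal $1$, so the values $N_c$ depend continuously on the weights. Whenever $N_c<1$,
\begin{equation}\label{eq:surplus}
N_c-G_c=(N_u-G_u)+g_c/2+\bar g_u/2+\eta_u.
\end{equation}
Hence $G\le N\le1$ everywhere, and $N=1$ on $B$. We take $\sigma=1-N$.

Once $N$ reaches $1$ on a path, it stays there, and the edge on which this happens contributes at most $1$. On the earlier edges, the terms $g_c/2+\bar g_u/2+\eta_u$ sum to at most $1$ by \eqref{eq:surplus}. Also $\sum_c(1-\pi_c)\le\ln(1/y_v)$ along the path. By \eqref{eq:lin} and Cauchy--Schwarz, the terms $|a_c|$ on these edges sum to at most $8\sqrt{2\ln(1/y_v)/s}+64$. Adding the three contributions proves the bound.
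\end{proof}

\begin{algorithm}[ht]
\caption{\textsc{Advance-On-Credit}}\label{alg:credit}
\begin{algorithmic}[1]
\For{step $t=0,1,2,\dots$}
\State Move the posts as in Lemma~\ref{lem:posts}.
\State Play two rounds. Stop if every vertex has been visited.
\State Expand every live, heavy, unblocked leaf $v$ with $R_v\ge2$.
\State $B\gets$ the live leaves that are light, or are both blocked and covered.
\State Over virtual time $[t,t+1]$, let every leaf $v$ evolve by $\dot R_v=\nu\sigma_vy_v^{-1/q}$.\label{line:ode}
\EndFor
\end{algorithmic}
\end{algorithm}

In line~\ref{line:ode}, $\sigma$ is the profile for $B$ and the current weights. The right-hand side is nonnegative and continuous, and it grows at most linearly by \eqref{eq:id}. So a solution exists on the whole interval, and we fix one. All values $R_u$ and $S_u$ are nondecreasing.

\begin{lemma}[Virtual dynamics]\label{lem:dyn}
Every virtual vertex $u$ satisfies $\dot R_u=\nu\sigma_uy_u^{-1/q}$. Every live leaf $v$ satisfies $y_v^{1/q}\ge1/2$ and
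\begin{equation}\label{eq:rate}
\sum_cS_{p(c)}\left|\frac d{dt}\ln\pi_c\right|\le\frac s{100},
\end{equation}
where $c\ne r$ ranges over the path from $r$ to $v$. In particular, $|\frac d{dt}\ln y_v|\le s/100$.
\end{lemma}
\begin{proof}
Differentiation gives $\dot R_u=\dot S_u=\sum_c\pi_c^{1+1/q}\dot R_c$. The first claim follows by induction from the leaves. Together with \eqref{eq:id}, it gives, for a child $c$ of $u$,
\[
\frac d{dt}\ln\pi_c=q\left(\frac{\dot S_u}{S_u}-\frac{\dot R_c}{R_c}\right)=\frac{q\nu(\sigma_u-\sigma_c)}{S_uy_u^{1/q}}.
\]
As long as $y_v\ge2^{-q}=k^{-2}$, Lemma~\ref{lem:profile} bounds the sum in \eqref{eq:rate} by $2q\nu\cdot78\sqrt{q/s}\le s/100$. Since $S_u\ge1$, the bound on $\ln y_v$ follows.

It remains to check that $y_v\ge k^{-2}$. This holds when $v$ is created, because its parent is heavy and $m\le k$. During a step with $v\in B$, the value $R_v$ is constant, so $y_v$ does not decrease by \eqref{eq:id}. In any other step, the live leaf $v$ starts heavy, and its mass stays above $4/k$ by the bound just proved.
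\end{proof}

\subsection{Moving the posts}
We extend $\pi_c$ and $S_{p(c)}$ to all times before the creation of $c$, including negative times, by their initial values. For a leaf $v$, define the \emph{lag}
\[
\Gamma_v(t)=\sum_c\int_{t-4S_{p(c)}(t)}^t\left|\frac d{dt'}\ln\pi_c(t')\right|dt',
\]
where again $c\ne r$ ranges over the path from $r$ to $v$.

\begin{lemma}[Posts]\label{lem:posts}
The posts can be moved online, by at most one edge per step, so that in step $t$ every leaf $v$ created before that step holds at least $ky_v(t)e^{-\Gamma_v(t)}-2$ posts.
\end{lemma}
\begin{proof}
We split the posts at each vertex according to delayed weights. The delay gives departing posts enough notice to walk back up.

First, if $v$ is a virtual vertex at distance $d$ below $u\ne v$, then
\begin{equation}\label{eq:height}
d\le2S_u.
\end{equation}
Indeed, when $v$ is created, iterating \eqref{eq:id} writes $S_uy_u^{1/q}$ as a sum of $d$ terms. Each has the form $d_wy_w^{1/q}$ or $R_vy_v^{1/q}$, and is at least $1/2$ by Lemma~\ref{lem:dyn}. Afterwards $S_u$ does not decrease.

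For an integer $i$, let $\kappa_u(i)$ be the least integer $t$ with $t+2S_u(t)\ge i$. Since $S_u$ is nondecreasing,
\begin{equation}\label{eq:delay}
|i-t|\le2S_u(t)\quad\Longrightarrow\quad t-4S_u(t)\le\kappa_u(i)\le t.
\end{equation}
For a child $c$ of $u$ and an integer $x\ge0$, put $\pi=\pi_c(\kappa_u(i))$. Let $f_c(x,i)=\lceil\pi x\rceil$ if $\pi>1/2$, and $f_c(x,i)=\lfloor\pi x\rfloor$ otherwise. At most one child is rounded up, so $\sum_cf_c(x,i)\le x$. Define $X_r(i)=k$ and
\[
X_c(i)=\min\{f_c(X_u(j),i'):i'\in\{i-1,i\},\ j\in\{i',i'+1\}\}.
\]
The value $X_v(t)$ involves the weights at an ancestor $u$ at distance $d$ only through $\kappa_u(i)$ with $|i-t|\le d$. By \eqref{eq:height} and \eqref{eq:delay}, it is known at time $t$.

In step $t$, we place $x_v(t)=X_v(t)$ posts in $T_v$ if $v$ is the root or was created before step $t$. For other vertices, $x_v(t)=0$. A vertex is never expanded in the step in which it is created. The definition of $X$ therefore gives
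\[
\sum_c\max\{x_c(t-1),x_c(t)\}\le\min\{x_u(t-1),x_u(t)\}.
\]
Equivalently, the number of posts at $u$ in step $t-1$ is at least $\sum_c(x_c(t)-x_c(t-1))_++(x_u(t-1)-x_u(t))_+$. This is the number that must leave $u$, so each post needs to cross at most one edge.

Finally, $X_v(t)$ is obtained from $k$ by successive rounded multiplications by weights $\pi_c(t_c)$, where $t-4S_{p(c)}(t)\le t_c\le t$. Rounding loses less than $1$, and only when the weight is at most $1/2$. By induction along the path, the accumulated loss is at most $2$. Thus $X_v(t)\ge k\prod_c\pi_c(t_c)-2\ge ky_v(t)e^{-\Gamma_v(t)}-2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:alg}}
Suppose that steps $0,\dots,H-1$ reach line~\ref{line:ode}. Let $H_1$ be the number of these steps in which $y(B)>e^{-2s}$ when $B$ is chosen, and let $H_2=H-H_1$.

We first bound $H_1$. By Lemma~\ref{lem:busy}, a light leaf $v\in B$ has a busy robot below it, and $1\ge e^{-s}ky_v/4$. Any other leaf $v\in B$ is the post of at least $e^{-s}ky_v/2$ busy robots. Each robot is counted at most twice. So each of these steps has at least $e^{-3s}k/8$ busy robots, and
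\[
H_1\le64e^{3s}n/k.
\]
In each of the other $H_2$ steps, Lemma~\ref{lem:dyn} keeps $y(B)$ below $e^{-s}$. Then $\sigma_r\ge1/2$, and $R_r$ increases by at least $\nu/2$.

To bound $R_r$, fix a vertex $z$ that is still unvisited after step $H-1$. At all times, $z$ is below a live leaf. Let $\Gamma(t)$ be the lag of that leaf at the start of step $t$. Along the path to $z$, Lemma~\ref{lem:dyn} gives $\dot R_u\le2\nu\le1/8$. Hence $t-4S_u(t)\le t'\le t$ implies $t-t'\le8S_u(t')$, which holds for at most $9S_u(t')$ integers $t\ge t'$. Exchanging sum and integral and using \eqref{eq:rate}, we get
\[
\sum_{t<H}\Gamma(t)\le9sH/100.
\]
Thus $\Gamma(t)>s$ in at most $H/8$ steps.

Consider a step in which the leaf $v$ above $z$ enters line~\ref{line:ode} with $R_v\ge2$ and $v\notin B$. It is not new, it is heavy, and it was not expanded. So it is blocked, and therefore not covered. By Lemma~\ref{lem:posts}, this forces $\Gamma(t)>s$. These are the steps in which $v$ advances on credit, and together they add at most $2\nu H/8$ to the leaf values on the path. Apart from them, each vertex of the path reaches a value of at most $3$ as a leaf.

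Since $S_u\le R_c$ for every child $c$ of $u$, we conclude that
\[
\nu H_2/2\le R_r\le3D+\nu H/4.
\]
Hence $H\le2H_1+12D/\nu$, as claimed.\qed

\section{Proofs of the Main Results}
\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:tradeoff}]
Apply Proposition~\ref{prop:alg} with $s=\max\{2,\frac13\ln\Lambda\}$. If $k<4e^s$, then $k=O(1)$, and depth-first search by one robot suffices.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:random}]
For bounded $k$, use depth-first search. Otherwise take $\Lambda=2+\sqrt x\le k$. Since $\E D=O(\sqrt n)$, the depth term is within the claimed bound. If $x\le1$, then $\Lambda n/k=O(n/k)$. If $x>1$, then $\Lambda n/k=O(\sqrt n\log^{3/2}n/\sqrt x)$, which is also within the bound.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:tradeoff}]
Let $\beta=(\log k/\log\Lambda)^{3/2}$, and let $\varepsilon$ be a small constant. Long paths show that $g\ge1/2$, so we may assume that $\beta\ge2/\varepsilon$. Choose an odd $n$ with $\varepsilon\beta k/(2\Lambda)\le\sqrt n\le\varepsilon\beta k/\Lambda$. Then $k\le n$, $\log n=\Theta(\log k)$, and $x=O(\Lambda\log^{3/2}\Lambda/\varepsilon)$.

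By Theorem~\ref{thm:random}, the expected time on a random binary tree is $\Omega(\beta\sqrt n/\log^{3/2}(1/\varepsilon))$. This exceeds $2\varepsilon\beta\sqrt n$ for small $\varepsilon$, whereas $\Lambda n/k\le\varepsilon\beta\sqrt n$. Hence $g\,\E D\ge\varepsilon\beta\sqrt n$, and $g=\Omega(\beta)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
For the upper bound, take $\Lambda=\log k$ in Theorem~\ref{thm:tradeoff}. For the lower bound, take an odd $n\in\{k^2,k^2+1\}$ in Theorem~\ref{thm:random}. Then $\E\,\OPT=O(k)$, while every algorithm needs $\Omega(k(\log k/\log\log k)^{3/2})$ expected rounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pred}]
Take a random binary tree with $k=\lceil\sqrt n\rceil$, and predict $1$ everywhere. The predictions carry no information, $\mu=n$, and $E_1\le n(D+1)$. This gives the claims about $\mu$ and $E_1$.

For the last claim, we use the dilation argument of \cite{CHMV26}. Replace each edge by a path of $2a+1$ edges and again predict $1$, so that $E=\Theta(an)$. Simulate the algorithm in batches of $a$ rounds. Before each batch, move each real robot to the original vertex nearest to its simulated copy. This takes one round, and the copy can visit no other original vertex during the batch. As $a\to\infty$, a guarantee of $O(\OPT)+o(E)$ yields $O(n/k+D)$ expected rounds on the original tree. For large $k$, this contradicts Theorem~\ref{thm:random}.
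\end{proof}

\section{Conclusion and Discussion}
We determined, up to constant factors, the time that a team needs to explore a random binary tree, and showed that the same trees are extremal for worst-case guarantees. The cost of exploring without a map therefore does not come from an adaptive adversary. The ordinary fluctuations of a branching process already force all of it. Several questions are not answered by our proofs.

\begin{enumerate}
\item Our algorithm loses a constant factor on the term $n/k$. For which team sizes can a random binary tree be explored in $(2+o(1))n/k$ rounds?
\item The lower bound uses the finite variance of the offspring distribution. Does the exponent $3/2$ persist for critical trees with heavy-tailed offspring?
\item For $k=n^{1/2+\varepsilon}$, does the optimal expected time divided by $\sqrt n$ converge, and if so, to which function of $\varepsilon$?
\end{enumerate}

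\end{document}
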